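# A short proof of the fractional Yamabe theorem for Poincaré–Einstein manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mayer and Ndiaye proved that the conformal infinity of a Poincaré–Einstein manifold carries a metric of constant fractional scalar curvature if it is locally conformally flat or two-dimensional, under the usual spectral hypothesis. We give a short proof by the maximum principle. It needs no flatness assumption, and it produces a minimizer of the fractional Yamabe functional.

## 1. Introduction

Let $\overline X$ be a compact connected manifold of dimension $n+1\ge 3$, with interior $X$ and boundary $M$. Let $g^+$ be a Poincaré–Einstein metric on $X$. This means that $\mathrm{Ric}_{g^+}=-ng^+$ and that $\rho^2g^+$ extends to a smooth metric on $\overline X$, where $\rho$ is a defining function of $M$. Let $[h]$ be the induced conformal class on $M$. Fix $\gamma\in(0,1)$, and assume throughout that the bottom of the spectrum satisfies

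$$\lambda_1(-\Delta_{g^+})>\frac{n^2}{4}-\gamma^2. \tag{1}$$

Let $P_h$ be the fractional conformal Laplacian of order $2\gamma$, recalled in §2. The fractional scalar curvature, or $Q^\gamma$-curvature, is $Q_h=P_h1$. Put

$$q=\frac{2n}{n-2\gamma},\qquad E(f)=\int_M fP_hf\,dv_h,\qquad Y=\inf_{0\ne f\in H^\gamma(M)}\frac{E(f)}{\|f\|_q^2}.$$

The corresponding constants of the unit sphere are

$$Q_0=\frac{\Gamma(n/2+\gamma)}{\Gamma(n/2-\gamma)},\qquad Y_0=Q_0|S^n|^{2\gamma/n}.$$

Fix $p\in X$, let $r=d_{g^+}(p,\cdot)$, and define the asymptotic volume ratio

$$\theta=\lim_{R\to\infty}\frac{\operatorname{Vol}B_X(p,R)}{\operatorname{Vol}B_{\mathbb H^{n+1}}(R)}\le 1 .$$

**Theorem.** *Let $n\ge2$ and $\gamma\in(0,1)$, and assume (1).*

*(a) We have $Y\le\theta^{2\gamma/n}Y_0$. In particular, $Y<Y_0$ unless $X$ is isometric to $\mathbb H^{n+1}$.*

*(b) The infimum $Y$ is attained by a smooth function $f>0$. The metric $f^{4/(n-2\gamma)}h$ has constant $Q^\gamma$-curvature.*

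Part (b) contains the main theorem of Mayer and Ndiaye [MN]. That theorem gives a metric of constant $Q^\gamma$-curvature under (1) when $n=2$ or $M$ is locally conformally flat.

### Previous results

González and Qing [GQ] posed the problem. They proved a Hopf lemma for $P_h$ and showed that $Y<Y_0$ implies the existence of a minimizer. Kim, Musso and Wei [KMW] proved $Y<Y_0$ under various local conditions. In the locally flat and two-dimensional cases their result is conditional on a conjectured fractional positive mass theorem.

Mayer and Ndiaye avoided that conjecture by using the barycenter method of Bahri and Coron. Ndiaye, Sire and Sun [NSS] used the same method to complete the existence theory for all Poincaré–Einstein manifolds satisfying (1). These proofs need Green's function expansions, bubble interaction estimates, a decomposition of Palais–Smale sequences, and the homology of barycenter spaces. The barycenter method does not give a minimizer.

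The closest work is that of Wang and Zhou [WZ], who built on [DJ, LQS]. They proved inequality (a) when $[h]$ has nonnegative classical Yamabe type. Together with [GQ], this yields (b) in that case. Their hypothesis is stronger than (1), and it excludes, for example, every surface of genus at least two. Their proof estimates the weighted energy of a nonsmooth test function. It uses two special compactifications, a weighted trace inequality of Case and Chang, the fine structure of the cut locus, and mean curvature asymptotics.

### What is new

The main contribution is the proof of (a), which replaces the energy estimate by a comparison **at one point**.

For any metric in $[h]$, a shortest path from $p$ to a level set of the geodesic defining function continues to infinity as a minimizing ray. The maximum principle bounds $Q_h$ at the endpoint of this ray (Lemma 4). Applied to the metric defined by the first eigenfunction of $P_h$, this bounds the first eigenvalue. Hölder's inequality then gives (a).

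The argument needs no bubbles, Green's functions, weighted Sobolev spaces, analysis of the cut locus, or topology. It treats all $n\ge 2$, all $\gamma\in(0,1)$ and all signs of $Y$ together. To my knowledge, (a) and the existence of a minimizer have not been stated before under (1) alone.

Several ingredients are known. The comparison function $\Phi(r)$ in §4 is the one used in [WZ]. Lemma 3 is a weak form of estimates in [DJ, LQS]. Lemma 2 and Proposition 5 are essentially due to [GQ]. The use of a nearest point is modelled on the classical inscribed radius estimate [K], studied at conformal infinity in [J]. We prove everything we need from these papers, and quote only the background in §2.

## 2. Background

Put $s=\frac n2+\gamma$ and
$$L=-\Delta_{g^+}-s(n-s),\qquad\text{where}\quad s(n-s)=\tfrac{n^2}4-\gamma^2>0.$$
All functions are real valued. All $o$ and $O$ terms at infinity are uniform on $M$.

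**Normal form** [GZ]. Each metric $h$ in the conformal class determines a geodesic defining function $y=y_h$ and a collar of $M$ on which
$$g^+=y^{-2}(dy^2+h_y),\qquad h_y=h+O(y^2),$$
with $h_y$ smooth up to $y=0$. If $\hat h=e^{2\psi}h$, then $y_{\hat h}/y_h$ has boundary value $e^\psi$. We write
$$t=t_h=\log(2/y),\qquad g^+=dt^2+g_t,\qquad g_t=y^{-2}h_y.$$
The lines $t\mapsto(x,t)$, for $x\in M$, are unit speed geodesics.

**The operator $P_h$** [GZ, JS, CG]. For every $f\in C^\infty(M)$ there is a solution $u_f\in C^\infty(X)$ of $Lu_f=0$ with

$$u_f=y^{n-s}\bigl(f-c_\gamma\, y^{2\gamma}P_hf+o(y^{2\gamma})\bigr),\qquad c_\gamma=\frac{\Gamma(1-\gamma)}{4^\gamma\,\Gamma(1+\gamma)}>0. \tag{2}$$

This expansion defines $P_h$. No further terms appear when $\gamma\ge\frac12$, because $h_y=h+O(y^2)$.

The operator $P_h$ is a self-adjoint classical pseudodifferential operator with principal symbol $|\xi|_h^{2\gamma}$. Its spectrum is therefore discrete and bounded below, and its eigenfunctions are smooth. It is conformally covariant:

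$$P_{\hat h}\varphi=f^{1-q}P_h(f\varphi)\qquad\text{for }\hat h=f^{4/(n-2\gamma)}h. \tag{3}$$

Hence $Y$ does not depend on the choice of $h$ in its class.

**The sphere** [Li, Be]. The round sphere, as the conformal infinity of $\mathbb H^{n+1}$, has $Q^\gamma$-curvature $Q_0$. The sharp Sobolev inequality states that

$$Y_0\|v\|_{L^q(\mathbb R^n)}^2\le\|(-\Delta)^{\gamma/2}v\|_{L^2(\mathbb R^n)}^2\qquad\text{for }v\in H^\gamma(\mathbb R^n). \tag{4}$$

**Comparison geometry** [SY, Pe]. Since $\mathrm{Ric}\ge-ng^+$, we have $\Delta r\le n\coth r$ weakly on $X\setminus\{p\}$. By the Bishop–Gromov theorem, the limit $\theta$ exists and is at most $1$, with equality only if $X$ is isometric to $\mathbb H^{n+1}$.

We also use the Sobolev and Rellich embeddings, Gårding's inequality and the standard mapping properties of pseudodifferential operators [T].

## 3. The maximum principle

**Lemma 1.** *Let $u$ be locally Lipschitz on $X$. If $Lu\le0$ weakly and $u^+=o(y^{n-s})$, then $u\le0$.*

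*Proof.* Let $u_1$ be the solution (2) with $f=1$. For $\varepsilon>0$, the function $w=(u-\varepsilon u_1)^+$ has compact support. Testing $L(u-\varepsilon u_1)\le0$ against $w$ gives
$$\int_X|\nabla w|^2\le s(n-s)\int_Xw^2 .$$
By (1), $w=0$. Let $\varepsilon\to0$. ∎

**Lemma 2.** *For all large $k$, the operator $G_k=(P_h+k)^{-1}$ maps nonzero continuous functions $g\ge0$ to strictly positive functions. Moreover, $E(|f|)\le E(f)$ for $f\in H^\gamma(M)$, and the lowest eigenvalue of $P_h$ has a smooth positive eigenfunction.*

*Proof.* We first prove a Hopf lemma:

$$0\le f\in C^\infty(M),\quad f\not\equiv0,\quad f(x_0)=0\quad\Longrightarrow\quad P_hf(x_0)<0. \tag{5}$$

By Lemma 1, $u_f\ge0$. So $u_f$ is superharmonic and not identically zero, hence positive on $X$. The normal form gives
$$Ly^\beta=\bigl(\beta(n-\beta)-s(n-s)\bigr)y^\beta+O(y^{\beta+2}).$$
Thus $w=y^s+y^{s+1}$ satisfies $Lw=-(1+2\gamma)y^{s+1}+O(y^{s+2})\le0$ on a small collar $\{y\le\delta\}$.

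Choose $\eta>0$ with $\eta w<u_f$ on $\{y=\delta\}$. Then $(\eta w-u_f)^+$, extended by zero, is a weak subsolution on $X$ of size $O(y^s)$. It vanishes by Lemma 1. So $u_f\ge\eta y^s$ on the collar, and (2) at $x_0$ gives (5).

Now take $k$ so large that $P_h+k$ is positive definite and $Q_h+k>0$. Let $g\ge0$ be smooth and nonzero, and let $f=G_kg$. Suppose that $m=\min f=f(x_0)\le0$. We have
$$g=P_h(f-m)+m(Q_h+k).$$
If $f$ is constant, this gives $g\le0$. Otherwise (5) gives $g(x_0)<0$. Both are impossible, so $f>0$.

By density, $G_k$ preserves nonnegativity in $L^2$. Every nonzero continuous $g\ge 0$ dominates a nonzero smooth nonnegative function, so the first assertion follows.

Next, $\langle G_k|f|,|f|\rangle-\langle G_kf,f\rangle=4\langle G_kf^+,f^-\rangle\ge0$. Expansion in eigenfunctions gives
$$E(f)=\lim_{k\to\infty}k\,\langle f-kG_kf,f\rangle .$$
Hence $E(|f|)\le E(f)$; this is the Beurling–Deny argument. In particular, if $f$ is an eigenfunction for the lowest eigenvalue $\mu$, then so is $|f|$. It is therefore smooth, and $|f|=(\mu+k)G_k|f|>0$. ∎

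## 4. Proof of part (a)

### The distance function at infinity

**Lemma 3.** *The function $r-t_h$ extends continuously to $M$. Its boundary value $b_h$ satisfies*

$$b_{e^{2\psi}h}=b_h+\psi,\qquad \int_Me^{-nb_h}\,dv_h=\theta\,|S^n|. \tag{6}$$

*Proof.* We have $\nabla^2t=\frac12\partial_tg_t=g_t-\frac1{2y}\partial_yh_y$. So we can choose $T$ such that the collar $\{t\ge T\}$ does not contain $p$, and $\nabla^2t\ge\frac12g_t$ on it.

Let $z$ be a point with $t(z)>T$ at which $r$ is differentiable. Take a unit speed minimizing geodesic from $p$ to $z$. Let $\sigma:[0,\ell]\to X$ be the part after its last point on $\{t=T\}$. Then $\ell\ge t(z)-T$, and $a=(t\circ\sigma)'$ satisfies
$$|a|\le1,\qquad a(0)\ge0,\qquad a'=\nabla^2t(\sigma',\sigma')\ge\tfrac12(1-a^2).$$
Hence $a\ge0$ and $a'\ge\frac12(1-a)$, so $0\le1-a(\ell)\le e^{-\ell/2}$. Since $a(\ell)=\partial_tr(z)$, we obtain
$$|\partial_t(r-t)|\le e^{-(t-T)/2}\quad\text{almost everywhere.}$$

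As $r$ is Lipschitz, we may integrate in $t$. For $t_2\ge t_1\ge T$,
$$\bigl|(r-t)(x,t_2)-(r-t)(x,t_1)\bigr|\le2e^{-(t_1-T)/2}.$$
This holds for almost every $x$, and then for every $x$ by continuity. So $r-t$ converges uniformly to a continuous function $b_h$.

The first identity in (6) follows from $t_h-t_{\hat h}=\log(y_{\hat h}/y_h)$. For the second, note that $dV_{g^+}=(1+o(1))2^{-n}e^{nt}\,dt\,dv_h$ and $r=t+b_h+o(1)$. Therefore
$$\operatorname{Vol}B_X(p,R)\sim\frac{e^{nR}}{n2^n}\int_Me^{-nb_h}\,dv_h,\qquad\text{while}\qquad \operatorname{Vol}B_{\mathbb H^{n+1}}(R)\sim\frac{e^{nR}}{n2^n}|S^n|.\qquad ∎$$

### The comparison function

Hyperbolic space satisfies (1), since its $\lambda_1$ is $n^2/4$. For the round metric at infinity, $t$ is the distance from the origin. By Lemma 1, the solution $u_1$ on $\mathbb H^{n+1}$ is unique and nonnegative. It is therefore radial, equal to $\Phi(t)$ for a smooth even function $\Phi\ge0$. By (2),

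$$\Phi(t)=(2e^{-t})^{n-s}\Bigl(1-c_\gamma Q_0(2e^{-t})^{2\gamma}+o(e^{-2\gamma t})\Bigr). \tag{7}$$

The equation $Lu_1=0$ reads
$$\bigl(\sinh^n t\;\Phi'\bigr)'=-s(n-s)\sinh^n t\;\Phi,$$
so $\Phi'\le0$ on $[0,\infty)$.

Return to $X$. The function $\Phi(r)$ is locally Lipschitz, and it is smooth near $p$. Laplacian comparison gives

$$L\,\Phi(r)=\Phi'(r)\,(n\coth r-\Delta r)\le0\quad\text{weakly on }X. \tag{8}$$

### The one-point estimate

**Lemma 4.** *For every metric $h$ in the conformal class there is a point $x_0\in M$ with*
$$Q_h(x_0)\le Q_0\,e^{-2\gamma b_h(x_0)}.$$

*Proof.* Fix a collar $\{t\ge T\}$ not containing $p$. Let $(x_0,T)$ be a point of $\{t=T\}$ nearest to $p$, and write its distance from $p$ as $T+m$. Every path from $p$ into the collar crosses $\{t=T\}$, and $|\nabla t|=1$ in the collar. Hence, for $t\ge T$,
$$r(x,t)\ge t+m\quad\text{for all }x,\qquad r(x_0,t)=t+m.$$
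In particular, $m=b_h(x_0)$.

Since $\Phi$ is nonincreasing, (7) gives
$$e^{(n-s)m}\,\Phi(r)\le e^{(n-s)m}\,\Phi(t+m)=y^{n-s}\bigl(1-c_\gamma Q_0e^{-2\gamma m}y^{2\gamma}+o(y^{2\gamma})\bigr),$$
with equality on the line $x=x_0$. By this bound and (8), Lemma 1 applies to $e^{(n-s)m}\Phi(r)-u_1$. Thus $e^{(n-s)m}\Phi(r)\le u_1$ on $X$. On the line $x=x_0$, by (2), this says
$$1-c_\gamma Q_0e^{-2\gamma m}y^{2\gamma}\le1-c_\gamma Q_h(x_0)\,y^{2\gamma}+o(y^{2\gamma}).$$
Subtract $1$, divide by $y^{2\gamma}$ and let $y\to0$. ∎

### Conclusion of the proof of (a)

Let $\varepsilon>0$. Smooth functions are dense in $C(M)$, so by the first identity in (6) we can choose $h$ in the conformal class with $0\le b_h\le\varepsilon$. The second identity then gives
$$\operatorname{Vol}(M,h)\le e^{n\varepsilon}\theta|S^n|.$$

By Lemma 2 there is a smooth $f>0$ with $P_hf=\mu f$. Put $\hat h=f^{4/(n-2\gamma)}h=e^{2\psi}h$. By (3) and (6),
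$$Q_{\hat h}=\mu\, e^{-2\gamma\psi},\qquad b_{\hat h}=b_h+\psi.$$
Apply Lemma 4 to $\hat h$. The factor $e^{-2\gamma\psi(x_0)}$ cancels, leaving
$$\mu\le Q_0e^{-2\gamma b_h(x_0)}\le Q_0.$$
By Hölder's inequality,
$$Y\le\mu\frac{\|f\|_2^2}{\|f\|_q^2}\le Q_0\operatorname{Vol}(M,h)^{2\gamma/n}\le e^{2\gamma\varepsilon}\,\theta^{2\gamma/n}\,Y_0 .$$
Let $\varepsilon\to0$. The second statement in (a) follows from the equality case of the Bishop–Gromov theorem. ∎

## 5. Proof of part (b)

By (a), either $Y<Y_0$, or $Y=Y_0$ and $X$ is isometric to $\mathbb H^{n+1}$.

### The case $Y<Y_0$

This is the standard Aubin-type criterion of [GQ]. We include a proof, since that paper assumes $n\ge3$. The compactness argument follows Brezis and Lieb [BL], and the regularity argument is of Brezis–Kato type.

**Proposition 5.** *If $Y<Y_0$, then there is a smooth $f>0$ with $\|f\|_q=1$ and $P_hf=Yf^{q-1}$.*

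Such an $f$ attains $Y$. By (3), the metric $f^{4/(n-2\gamma)}h$ has constant $Q^\gamma$-curvature $Y$.

*Proof.* **Step 1: weakly null sequences.** We claim that if $v_j\rightharpoonup0$ in $H^\gamma(M)$, then

$$E(v_j)\ge Y_0\|v_j\|_q^2-o(1). \tag{9}$$

Fix $\varepsilon\in(0,1)$. Choose finitely many smooth functions $\chi_i$ with $\sum\chi_i^2=1$, each supported in a chart in which $h$ is close to the Euclidean metric. If it is close enough, then $\sqrt{\det h}\,P_h-(1-\varepsilon)(-\Delta)^\gamma$ has positive principal symbol in each chart. Gårding's inequality and (4) then give
$$E(\chi_iv_j)\ge(1-\varepsilon)\|(-\Delta)^{\gamma/2}(\chi_iv_j)\|_{L^2(\mathbb R^n)}^2-C\|v_j\|_2^2\ge(1-\varepsilon)^2Y_0\|\chi_iv_j\|_q^2-o(1).$$

The operator $P_h-\sum\chi_iP_h\chi_i$ has order $2\gamma-1$. By Rellich's theorem, $E(v_j)=\sum_iE(\chi_iv_j)+o(1)$. Also
$$\sum_i\|\chi_iv_j\|_q^2=\sum_i\|\chi_i^2v_j^2\|_{q/2}\ge\|v_j\|_q^2.$$
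Since $\|v_j\|_q$ is bounded and $\varepsilon$ is arbitrary, (9) follows.

**Step 2: a minimizer.** By Gårding's inequality, $Y$ is finite, and any minimizing sequence with $\|f_j\|_q=1$ is bounded in $H^\gamma$. By Lemma 2 we may take $f_j\ge0$. After passing to a subsequence, $f_j\to f\ge0$ weakly in $H^\gamma$ and almost everywhere.

Put $v_j=f_j-f$ and $\alpha=\|f\|_q^q\in[0,1]$. Weak convergence gives $E(f_j)=E(f)+E(v_j)+o(1)$. The Brezis–Lieb lemma gives $\|v_j\|_q^q\to1-\alpha$. By (9),
$$Y\ge Y\alpha^{2/q}+Y_0(1-\alpha)^{2/q}.$$
Suppose that $\alpha<1$. If $Y\le0$, the right side exceeds $Y$, because $Y\alpha^{2/q}\ge Y$. If $Y>0$, it is at least $Y\alpha+Y_0(1-\alpha)>Y$. Hence $\alpha=1$.

Now (9) gives $E(f)\le Y$. So $f$ is a minimizer, and it solves $P_hf=Yf^{q-1}$ weakly.

**Step 3: regularity and positivity.** For large $k$, write the equation as
$$f=G_k(Vf),\qquad V=k+Yf^{q-2}\in L^{n/(2\gamma)}.$$
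The operator $G_k$ is pseudodifferential of order $-2\gamma>-n$, so its kernel is $O(d_h(x,x')^{2\gamma-n})$. Define
$$K_Nv=G_k(\mathbf 1_{\{f>N\}}Vv).$$
For $q\le m<\infty$, the Hardy–Littlewood–Sobolev and Hölder inequalities give
$$\|K_Nv\|_m\le C_m\,\|\mathbf 1_{\{f>N\}}V\|_{n/(2\gamma)}\,\|v\|_m .$$

Fix such an $m$. For large $N$, the operator $K_N$ has norm less than $1$ on both $L^q$ and $L^m$. The function $(1-K_N)f=G_k(\mathbf 1_{\{f\le N\}}Vf)$ is bounded. The Neumann series for $(1-K_N)^{-1}$ therefore shows that $f\in L^m$.

Thus $Vf\in L^m$ for every finite $m$, and $f=G_k(Vf)$ is Hölder continuous. Increase $k$ so that $V>0$. Then $f>0$ by Lemma 2.

Finally, $Vf$ is now a smooth function of $f$, and $G_k$ gains $2\gamma$ derivatives in the Hölder–Zygmund scale. By iteration, $f\in C^\infty(M)$. ∎

### The case $Y=Y_0$

Here $X$ is isometric to $\mathbb H^{n+1}$. We check that the round metric seen from $p$ is a smooth solution in the given compactification.

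On hyperbolic space, $\cosh r$ is smooth and $\nabla^2\cosh r=(\cosh r)\,g^+$. So $\partial_t^2\cosh r=\cosh r$ in the collar, and
$$2\cosh r=A(x)e^t+B(x)e^{-t}\qquad\text{with }A,B\in C^\infty(M).$$
Letting $t\to\infty$ gives $A=e^{b_h}$, so $b_h$ is smooth.

Replace $h$ by $e^{-2b_h}h$. By (6), we now have $b_h=0$ and $\operatorname{Vol}(M,h)=|S^n|$. For this metric $A=1$, and hence $2e^{-r}=y(1+O(y^2))$. By (7),
$$\Phi(r)=y^{n-s}\bigl(1-c_\gamma Q_0y^{2\gamma}+o(y^{2\gamma})\bigr).$$
Since $L\Phi(r)=0$, Lemma 1 gives $u_1=\Phi(r)$. Comparing with (2), we get $Q_h\equiv Q_0$. Finally,
$$\frac{E(1)}{\|1\|_q^2}=Q_0|S^n|^{2\gamma/n}=Y_0=Y,$$
so this metric is a minimizer. This completes the proof of the Theorem. ∎
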